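\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Length of restricted projections]{Length of restricted projections and transversality of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider one-parameter families of projections to the line, in
  which tangencies are allowed but have bounded order. A Frostman
  measure with exponent larger than one is shown to have absolutely
  continuous projections for almost every parameter. In particular, a
  Borel set in $\R^n$ of dimension larger than one projects onto a set
  of positive length in almost every direction along a non-degenerate
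  curve. This was known for $n \leq 3$. We also obtain absolute
  continuity of the \textsc{srb}-measures of the Belykh map for almost
  every contraction rate at which the map expands area. The proofs
  rest on a transversality lemma for a restricted set of points.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{Marstrand}, Marstrand proved two facts about a Borel set $E$
in the plane. If its Hausdorff dimension $\dim E$ is at most $1$, then
almost every orthogonal projection of $E$ has the same dimension. If
$\dim E > 1$, then almost every projection has positive length.
F\"assler and Orponen \cite{FO} asked what remains of this in higher
dimension when the directions are confined to a curve. Here one
considers
\begin{equation}\label{eq:curve}
  \Pi_t(x) = x \cdot v(t), \qquad x \in \R^n, \qquad
  \det \bigl( v(t), v'(t), \ldots, v^{(n-1)}(t) \bigr) \neq 0 .
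\end{equation}

For $n = 3$, the statement about dimension was proved for a special
curve by K\"aenm\"aki, Orponen and Venieri \cite{KOV}, and for general
curves in \cite{PYZ} and \cite{GGM}. Harris \cite{Harris} proved the
statement about length, which answered a question from \cite{KOV}. For
arbitrary $n$, the statement about dimension is due to Gan, Guo and
Wang \cite{GGW} and to Zahl \cite{Zahl}. Their estimates lose a small
power of the scale, and therefore say nothing about length. As far as
we know, the statement about length has been open for all $n \geq 4$.

The classical way to obtain positive length is transversality. One
asks that each normalised difference
$g(t) = (\Pi_t(x) - \Pi_t(x'))/|x - x'|$ satisfies
\begin{equation}\label{eq:classical}
  |g(t)| < c \quad \Longrightarrow \quad |g'(t)| > c ,
\end{equation}
see Peres and Schlag \cite{PS}. For \eqref{eq:curve} this is false as
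soon as $n \geq 3$, since $g$ may have a double zero. The same
obstacle occurs for the series $\sum \pm \lambda^j$, where Solomyak
\cite{Solomyak} verified \eqref{eq:classical} for $\lambda < 0.64$,
and where double zeros appear slightly further on \cite{SS}. For
self-similar measures the obstacle has been overcome
\cite{Hochman,Shmerkin,SSS}, by means of a convolution structure which
a general measure does not have.

F\"arm and Persson \cite{FP} dealt with it in another way. They
observed that \eqref{eq:classical} is needed only for those pairs of
sequences which occur in the system under study. For their maps these
sequences lie in a $\beta$-shift, and on this smaller set they could
prove transversality for a larger range of $\lambda$.

We also pass to a smaller set, but in our setting none is given, so that
one has to be constructed. At each scale, and on each short interval
of parameters, we delete a set of points of small measure. The set is
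chosen so that the remaining pairs which violate \eqref{eq:classical}
are too few to affect the usual $L^2$-estimate. For this it is enough
that the order of the tangencies is bounded. We obtain the statement
about length for all $n$, as a special case of a general theorem. The
theorem also applies to unions of plane curves, and to the Belykh map,
where the measure itself varies with the parameter.

The one deep result that we use is the discretised projection theorem
from \cite{GGW}. Several other ideas are borrowed. Estimating a
discarded part of a measure in $L^1$ and the rest in $L^2$ comes from
\cite{GIOW} and \cite{Harris}, and $L^1$-norms of Littlewood--Paley
pieces were recently used for dynamically defined measures in
\cite{ARW} and \cite{JS}. Our choice of an intermediate scale is of
the kind made in \cite{KS}, and approximation by polynomials is used
in \cite{Zahl}. The new step is Lemma~\ref{lem:trans}, which turns two
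estimates that both lose a small power into one that gains a power.

Section~\ref{sec:finite} defines transversality of finite order, and
Section~\ref{sec:moment} recalls the theorem of Gan, Guo and Wang and
adapts it to our families. The results are stated in
Section~\ref{sec:results}. Section~\ref{sec:trans} contains the
transversality lemma, and Section~\ref{sec:proofs} the remaining
proofs.

\section{Transversality of finite order}\label{sec:finite}

Let $\Omega \subset \R^D$ be a bounded Borel set and $J$ a compact
interval. We consider maps $\Pi_t \colon \Omega \to \R$, $t \in J$,
such that $t \mapsto \Pi_t(x)$ is $C^\infty$ for each $x$. Derivatives
are always taken with respect to $t$. Let $k \geq 1$ and
$0 \leq \eta < 1$. We call the family \emph{$(k,\eta)$-transversal} if
\begin{equation}\label{eq:smooth}
  \sup_{t \in J, \, x \in \Omega} |\Pi_t^{(i)}(x)| < \infty
  \qquad \text{for each } i \geq 0,
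\end{equation}
and there is a constant $C$ such that for all $t$, $x$ and $x'$,
\begin{equation}\label{eq:finite}
  C^{-1} |x - x'|^{1+\eta} \leq
  \max_{0 \leq i \leq k} |\Pi_t^{(i)}(x) - \Pi_t^{(i)}(x')|
  \leq C |x - x'|^{1-\eta} .
\end{equation}
Since $\Omega$ is bounded, the condition becomes weaker as $\eta$
increases. The case $k = 1$ is essentially the setting of \cite{PS}.
The family \eqref{eq:curve} is $(n-1, 0)$-transversal on any bounded
set.

All measures in this paper are finite, positive Borel measures. We
write $\Pi_t \mu$ for the image of $\mu$, and
\[
  \|\mu\|_s = \sup_{x, \, r > 0} \frac{\mu(B(x,r))}{r^s} .
\]
The letters $C$, $c$ and $\varepsilon$ denote positive constants which
may change from line to line. They may depend on the family and on the
exponents involved, but not on the scale $\delta$ or on the measure.

The exponent $\eta$ is included for the sake of power series. For
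$a \in \{-1,1\}^{\{0,1,\ldots\}}$ put
\begin{equation}\label{eq:series}
  \Pi_\lambda(a) = (1 - \lambda) \sum_{j=0}^\infty a_j \lambda^j .
\end{equation}
Fix $\lambda_* \in (0,1)$ and take $D$ with $\lambda_*^D \leq 1/3$. We
identify $a$ with the point
$\sum_j a_j \lambda_*^j e_{j \bmod D}$ in $\R^D$, where
$e_0, \ldots, e_{D-1}$ is the standard basis. If $a$ and $b$ first
differ at the index $n$, then
$\lambda_*^n \leq |a - b| \leq C \lambda_*^n$. The next proposition is
proved by a compactness argument like the one in
\cite[Lemma~1]{FP}, see also \cite{Hochman}.

\begin{proposition}\label{pro:series}
  There is a $k$ such that for each $\eta \in (0,1)$, the family
  \eqref{eq:series} is $(k,\eta)$-transversal on some compact interval
  $J$ with $\lambda_*$ in its interior.
\end{proposition}

\begin{proof}
  The functions $g(\lambda) = \Pi_\lambda(a) - \Pi_\lambda(b)$ with
  $a_0 \neq b_0$ form a compact set of analytic functions on the unit
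  disc, and none of them is identically zero. Suppose that for each
  $k$ one of them satisfies $|g^{(i)}(\lambda_*)| \leq 1/k$ for all
  $i \leq k$. A limit of these would vanish to infinite order at
  $\lambda_*$, which is impossible. Hence there is a $k$ such that
  $\max_{i \leq k} |g^{(i)}| \geq 1/(2k)$ on a neighbourhood of
  $\lambda_*$, for all such $g$.

  If $a$ and $b$ first differ at the index $n$, then
  $\Pi_\lambda(a) - \Pi_\lambda(b) = \lambda^n g(\lambda)$. Apply
  Leibniz' rule to $\lambda^n g$ and to
  $g = \lambda^{-n} (\lambda^n g)$. It shows that the maximum in
  \eqref{eq:finite} lies between $c (n+1)^{-k} \lambda^n$ and
  $C (n+1)^k \lambda^n$. It remains to take $J$ so short that
  $\lambda_*^{1+\eta/2} \leq \lambda \leq \lambda_*^{1-\eta/2}$ on
  $J$. Condition \eqref{eq:smooth} is clear.
\end{proof}

\section{Projections along the moment curve}\label{sec:moment}

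Let $\Pol_n$ be the space of real polynomials of degree less than $n$,
identified with $\R^n$ through
$P \mapsto (P(0), \ldots, P^{(n-1)}(0))$. For $1 \leq m \leq n$ we put
\[
  j_\tau^m P = \bigl( P(\tau), \ldots, P^{(m-1)}(\tau) \bigr) \in \R^m .
\]
By a $\delta$-cube we mean a cube of the grid $\delta \Z^m$.

\begin{theorem}[Gan--Guo--Wang {\cite[Theorem 2.1]{GGW}}]\label{the:GGW}
  Let $1 \leq m \leq n$, $0 < \alpha < m$ and $\zeta > 0$. There is a
  $c > 0$ with the following property. Let $0 < \delta < 1$ and let
  $\nu$ be a non-zero measure on the unit ball of $\Pol_n$ with
  $\|\nu\|_\alpha < \infty$. Let $\mathcal{W}$ be a set of pairs
  $(\tau, S)$, where $\tau \in \delta\Z \cap [-1,1]$ and $S$ is a
  $\delta$-cube. If each $P$ in the support of $\nu$ satisfies
  $j_\tau^m P \in S$ for at least $\delta^{\zeta - 1}$ of these pairs,
  then
  \[
    \# \mathcal{W} \geq c \, \frac{\nu(\Pol_n)}{\|\nu\|_\alpha} \,
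    \delta^{-1 - \alpha + 10^{10n} \sqrt{\zeta}} .
  \]
\end{theorem}

In \cite{GGW} the theorem is phrased with boxes that have $m$ sides of
length $\delta$ and $n - m$ sides of length $1$. The part of the unit
ball on which $j_\tau^m P \in S$ is covered by a bounded number of
such boxes, which gives the form above.

We need the corresponding estimate for a transversal family, and only
for $m = 1, 2$. Write $j_t^1(x) = \Pi_t(x)$ and
$j_t^2(x) = (\Pi_t(x), \Pi_t'(x))$.

\begin{proposition}\label{pro:crowded}
  Let the family be $(k,\eta)$-transversal with $\eta > 0$, and let
  $m \in \{1,2\}$ and $0 < \alpha \leq m$. Let $\nu$ be a measure on
  $\Omega$ with $\nu(\Omega) \leq 1$ and $\|\nu\|_\alpha \leq A$. For
  $0 < \delta < 1$ put
  \[
    B_t = \bigl\{\, x : \nu \{\, x' : |j_t^m(x') - j_t^m(x)| \leq \delta \,\}
    > A \delta^{\alpha - 5\eta} \,\bigr\} .
  \]
  Then $\int_J \nu(B_t) \dd t \leq C \delta^\varepsilon$, where $C$
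  and $\varepsilon$ do not depend on $\nu$, $A$ or $\delta$.
\end{proposition}

\begin{proof}
  We first treat polynomials. Let $\tilde\nu$ be a measure of mass at
  most $1$ on the unit ball of $\Pol_n$, with
  $\|\tilde\nu\|_{\tilde\alpha} \leq \tilde A$ and
  $0 < \tilde\alpha < m$. Call $P$ \emph{crowded} at $\tau$ if
  \[
    \tilde\nu \{\, \tilde P : |j_\tau^m \tilde P - j_\tau^m P| \leq \delta \,\}
    > \tilde A \delta^{\tilde\alpha - \eta} .
  \]
  We claim that
  \begin{equation}\label{eq:crowded}
    \int_{-1}^1 \tilde\nu \{\, P : P \text{ is crowded at } \tau \,\} \dd \tau
    \leq C \delta^\varepsilon .
  \end{equation}

  Suppose that $P$ is crowded at $\tau$, and let
  $\tau' \in \delta\Z \cap [-1,1]$ be within $\delta$ of $\tau$. On
  the unit ball, $j_\tau^m$ and $j_{\tau'}^m$ differ by at most
  $C\delta$. Hence some $\delta$-cube within distance $C\delta$ of
  $j_{\tau'}^m P$ has $j_{\tau'}^m \tilde\nu$-measure at least
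  $c \tilde A \delta^{\tilde\alpha - \eta}$. Let $\mathcal{W}$ consist
  of all $(\tau', S)$ such that $S$ is within distance $C\delta$ of a
  cube with this much measure. Since the total mass is at most $1$,
  \[
    \# \mathcal{W} \leq C \tilde A^{-1} \delta^{-1 - \tilde\alpha + \eta} .
  \]
  Let $N(P) \leq 3/\delta$ be the number of $(\tau', S) \in \mathcal{W}$
  with $j_{\tau'}^m P \in S$. The integral in \eqref{eq:crowded} is at
  most $2\delta \int N \dd \tilde\nu$. Choose $\zeta$ with
  $10^{10n} \sqrt{\zeta} = \eta/2$, and apply Theorem~\ref{the:GGW} to
  the restriction of $\tilde\nu$ to an arbitrary compact subset of
  $\{N \geq \delta^{\zeta - 1}\}$. This gives
  $\tilde\nu \{N \geq \delta^{\zeta-1}\} \leq C \delta^{\eta/2}$. So
  the integral is at most $2\delta^\zeta + C\delta^{\eta/2}$, and
  \eqref{eq:crowded} follows.

  We turn to the given family, and may assume that $\delta$ is small.
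  Divide $J$ into intervals of equal length $2h$, with $h$ comparable
  to $\delta^{\eta/(2k)}$. Fix an integer $n \geq 2k/\eta$, so that
  $n > k$ and $h^n \leq C\delta$. Consider one of the intervals, with
  centre $t_0$. Let $P_x \in \Pol_n$ be the Taylor polynomial at $0$
  of $\tau \mapsto \Pi_{t_0 + h\tau}(x)$, divided by a constant so
  large that all $P_x$ lie in the unit ball. Let $\tilde\nu$ be the
  image of $\nu$ under $x \mapsto P_x$.

  By \eqref{eq:finite} we have
  $|P_x - P_{x'}| \geq c h^k |x - x'|^{1+\eta}$. With
  $\tilde\alpha = \alpha/(1+\eta)$, which lies in
  $[\alpha - 2\eta, m)$, it follows that
  \[
    \|\tilde\nu\|_{\tilde\alpha} \leq C A h^{-k\tilde\alpha}
    \leq C A \delta^{-\eta} =: \tilde A .
  \]
  Let $t = t_0 + h\tau$ with $|\tau| \leq 1$. By \eqref{eq:smooth} and
  Taylor's formula, $|j_t^m(x') - j_t^m(x)| \leq \delta$ implies
  $|j_\tau^m P_{x'} - j_\tau^m P_x| \leq C_1 \delta$, for some
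  constant $C_1$. Moreover, for small $\delta$,
  \[
    \tilde A (C_1 \delta)^{\tilde\alpha - \eta}
    \leq C A \delta^{\alpha - 4\eta} \leq A \delta^{\alpha - 5\eta} .
  \]
  Thus if $x \in B_t$, then $P_x$ is crowded at $\tau$ on the scale
  $C_1 \delta$. By \eqref{eq:crowded}, the interval contributes at
  most $C h \delta^\varepsilon$ to $\int_J \nu(B_t) \dd t$. Summing
  over the intervals finishes the proof.
\end{proof}

\section{Results}\label{sec:results}

We use the Fourier transform
$\hat f(\xi) = \int f(y) e^{-2\pi i \xi y} \dd y$. Fix a Schwartz
function $\psi$ such that $\hat\psi$ is supported in
$\{1/2 \leq |\xi| \leq 2\}$ and
$\sum_{j \in \Z} \hat\psi(2^{-j}\xi) = 1$ for $\xi \neq 0$. Put
$\psi_\delta(y) = \delta^{-1} \psi(y/\delta)$. A measure $\nu$ on the
line is the sum of a Schwartz function and the functions
$\psi_{2^{-j}} * \nu$, $j \geq 1$, provided it has compact support.
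Such a measure is therefore absolutely continuous if
\begin{equation}\label{eq:criterion}
  \sum_{j \geq 1} \|\psi_{2^{-j}} * \nu\|_{L^1} < \infty .
\end{equation}

Our main theorem says that transversality of any finite order is
enough for absolute continuity. Nothing is assumed about the measure
except its dimension.

\begin{theorem}\label{the:main}
  Let $1 < s \leq 2$ and $\eta = (s-1)^2/(65D)$, and let $\Pi_t$ be a
  $(k,\eta)$-transversal family on $\Omega \subset \R^D$, for some
  $k$. There are $C, \varepsilon > 0$ such that
  \begin{equation}\label{eq:main}
    \int_J \|\psi_\delta * \Pi_t \mu\|_{L^1} \dd t
    \leq C \delta^\varepsilon \|\mu\|_s
  \end{equation}
  for all measures $\mu$ on $\Omega$ and all $0 < \delta < 1$.
  Moreover, there are $p > 1$ and $d < 1$ such that if
  $\|\mu\|_s < \infty$, then $\Pi_t \mu$ has a density in $L^p$ for
  all $t$ outside a set of Hausdorff dimension at most $d$.
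\end{theorem}

The problem described in the introduction has the following answer.

\begin{theorem}\label{the:length}
  Let $n \geq 2$, and let $v \colon J \to \R^n$ be a $C^\infty$ curve
  with $\det(v, v', \ldots, v^{(n-1)}) \neq 0$ on $J$. If
  $E \subset \R^n$ is a Borel set with $\dim E > 1$, then
  $\{\, x \cdot v(t) : x \in E \,\}$ has positive length for all $t$
  outside a set of Hausdorff dimension less than $1$.
\end{theorem}

Wolff \cite{Wolff} proved that the union of a family of circles has
positive area if the family has dimension larger than one. Zahl
\cite{Zahl} studied families of smooth curves with tangencies of
bounded order, and proved that the union has dimension two if the
family has dimension at least one. For such families we get the
conclusion of Wolff.

\begin{theorem}\label{the:curves}
  Let $k \geq 1$, and let $\mathcal{F}$ be a Borel subset of $C^k(J)$
  which is bounded in $C^i(J)$ for every $i$. Assume that there is a
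  $c > 0$ such that
  \[
    \max_{0 \leq i \leq k} |f^{(i)}(t) - g^{(i)}(t)| \geq c \|f - g\|_{C^k}
    \qquad \text{for all } f, g \in \mathcal{F}, \ t \in J .
  \]
  If $\mathcal{F}$ has Hausdorff dimension larger than $1$ in
  $C^k(J)$, then the union of the graphs of the functions in
  $\mathcal{F}$ has positive area.
\end{theorem}

Besicovitch sets show that dimension $1$ is not enough here, even for
straight lines.

Finally, let $|\kappa| < 1$, $1 < \beta \leq 2/(1 + |\kappa|)$ and
$0 < \lambda < 1$. The Belykh map of the square $[-1,1]^2$ is
\[
  T_\lambda(x,y) = \bigl( \lambda x + (1-\lambda) a, \ \beta y - (\beta - 1) a \bigr),
  \qquad
  a = \left\{ \begin{array}{rl} 1 & \text{if } y > \kappa x, \\
    -1 & \text{if } y \leq \kappa x . \end{array} \right.
\]
By an \textsc{srb}-measure we mean a weak limit point of the averages
$\frac1N \sum_{n=0}^{N-1} T_\lambda^n m$, where $m$ is normalised
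Lebesgue measure on the square.

\begin{theorem}\label{the:belykh}
  Fix $\kappa$ and $\beta$ as above. For Lebesgue almost every
  $\lambda \in (1/\beta, 1)$, every \textsc{srb}-measure of
  $T_\lambda$ is invariant and absolutely continuous with respect to
  two-dimensional Lebesgue measure.
\end{theorem}

The interval cannot be enlarged, since for $\lambda\beta < 1$ the
attractor has zero area. Earlier work on these maps, by Schmeling and
Troubetzkoy \cite{ST} and Persson \cite{Persson}, relies on
\eqref{eq:classical} and is confined to values of $\lambda$ where it
holds. When $\kappa \neq 0$, the distribution of the itineraries
depends on $\lambda$. A general treatment of measures that depend on
the parameter was given in \cite{BSSS}, again under
\eqref{eq:classical}.

We point out two limitations. Our exponents $p$ and $d$ are far from
optimal, and we do not treat the projections of higher rank which are
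also considered in \cite{GGW}.

\section{Transversality}\label{sec:trans}

In this section $s$, $\eta$ and the family are as in
Theorem~\ref{the:main}. We put $\theta = (s-1)/(5D)$, so that
$\theta(s-1) = 13\eta$.

If $\Pi_t \mu$ has bounded density, then the graphs
$t \mapsto \Pi_t(x)$ which pass within $\delta$ of a given point have
measure at most of order $\delta$. The lemma says that, after a small
set has been deleted, those which also have nearly a given slope have
much smaller measure.

\begin{lemma}\label{lem:trans}
  Let $\mu(\Omega) \leq 1$ and $\|\mu\|_s \leq 1$, and let $\delta$ be
  sufficiently small. There are disjoint Borel sets $\Omega_r$,
  indexed by the powers $r$ of two in $[\delta^{1/4}, \delta^\theta]$,
  and Borel sets $G_{r,t} \subset \Omega_r$, $t \in J$, such that
  \begin{equation}\label{eq:deleted}
    \mu \Bigl( \Omega \setminus \bigcup_r \Omega_r \Bigr) \leq C \delta^\varepsilon,
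    \qquad
    \int_J \mu(\Omega_r \setminus G_{r,t}) \dd t \leq C \delta^\varepsilon ,
  \end{equation}
  and such that for all $t \in J$ and $y, \sigma \in \R$,
  \begin{equation}\label{eq:gain}
    \mu \{\, x \in G_{r,t} : |\Pi_t(x) - y| \leq \delta, \
    |\Pi_t'(x) - \sigma| \leq r^{1-\eta} \,\} \leq C \delta^{1+\eta} .
  \end{equation}
\end{lemma}

\begin{proof}
  Let $Q_r(x)$ be the half-open dyadic cube of side $r$ which contains
  $x$, and let $r_1$ be the largest power of two with
  $r_1 \leq \delta^\theta$. We discard all $x$ with
  $\mu(Q_{r_1}(x)) < r_1^{D+1}$. These points have measure at most
  $C r_1$.

  For any other $x$, we have $\mu(Q_r(x))/r \leq C r^{s-1}$, which
  tends to $0$ with $r$. So this ratio attains a maximum over the
  powers of two $r \leq r_1$. Let $r(x)$ be the largest $r$ where it
  does so. For $r = r(x)$,
  \[
    C r^{s-1} \geq \frac{\mu(Q_r(x))}{r} \geq \frac{\mu(Q_{r_1}(x))}{r_1}
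    \geq r_1^D \geq 2^{-D} \delta^{(s-1)/5} .
  \]
  Hence $r(x) \geq \delta^{1/4}$ if $\delta$ is small. We put
  $\Omega_r = \{\, x : r(x) = r \,\}$, and the first part of
  \eqref{eq:deleted} holds.

  Fix $r$ and put $\rho = r^{1-\eta}$. For a dyadic cube $Q$ of side
  $r$ which meets $\Omega_r$, let $\nu_Q$ be the restriction of $\mu$
  to $Q \cap \Omega_r$, divided by $\mu(Q)$. If a dyadic cube
  $Q' \subset Q$ of side $r'$ meets $\Omega_r$, then
  $\mu(Q') \leq \mu(Q) r'/r$ by the maximality. Since $\nu_Q$ has mass
  at most $1$, this implies $\|\nu_Q\|_1 \leq C/r$.

  We now delete two kinds of points. First we apply
  Proposition~\ref{pro:crowded} to each $\nu_Q$, with $m = \alpha = 1$
  and on the scale $2\delta$. It gives sets $B_{Q,t}$ with
  $\int_J \nu_Q(B_{Q,t}) \dd t \leq C\delta^\varepsilon$, such that
  for $x \notin B_{Q,t}$,
  \begin{equation}\label{eq:fine}
    \mu \{\, x' \in Q \cap \Omega_r : |\Pi_t(x') - \Pi_t(x)| \leq 2\delta \,\}
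    \leq C \mu(Q) r^{-1} \delta^{1 - 5\eta} .
  \end{equation}
  Next, by the upper bound in \eqref{eq:finite}, there is a constant
  $C_2$ such that $j_t^2(Q \cap \Omega)$ has diameter at most
  $C_2 \rho$ for all $Q$ and $t$. We apply
  Proposition~\ref{pro:crowded} to $\mu$, with $m = 2$ and
  $\alpha = s$, on the scale $(C_2 + 4)\rho$. It gives sets $B_t$ with
  $\int_J \mu(B_t) \dd t \leq C \rho^\varepsilon$, such that for
  $x \notin B_t$,
  \begin{equation}\label{eq:coarse}
    \mu \{\, x' : |j_t^2(x') - j_t^2(x)| \leq (C_2 + 4) \rho \,\}
    \leq C \rho^{s - 5\eta} .
  \end{equation}
  Let
  \[
    G_{r,t} = \bigcup_Q (Q \cap \Omega_r) \setminus (B_{Q,t} \cup B_t) .
  \]
  Since $\sum_Q \mu(Q) \leq 1$ and $\rho \leq \delta^{\theta(1-\eta)}$,
  the second part of \eqref{eq:deleted} holds for some
  $\varepsilon > 0$.

  Let $S$ be the set in \eqref{eq:gain}, and assume that it contains a
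  point $x_0$. Every $x \in S$ satisfies
  $|j_t^2(x) - j_t^2(x_0)| \leq 4\rho$. So if $Q$ meets $S$, then
  $Q \cap \Omega$ is contained in the set in \eqref{eq:coarse} with
  $x = x_0$. The cubes which meet $S$ therefore have total measure at
  most $C\rho^{s-5\eta}$. In each of them we pick a point of $S$, and
  use \eqref{eq:fine} at this point to estimate $\mu(S \cap Q)$.
  Summing, we get
  \[
    \mu(S) \leq C \rho^{s-5\eta} r^{-1} \delta^{1-5\eta}
    \leq C r^{s-1-7\eta} \delta^{1-5\eta} .
  \]
  As $\delta \leq r \leq \delta^\theta$, the right-hand side is at
  most $C \delta^{1 + \theta(s-1) - 12\eta} = C\delta^{1+\eta}$.
\end{proof}

\begin{remark}
  The order $k$ and the degree $n$ in the proof of
  Proposition~\ref{pro:crowded} affect the size of the deleted set,
  which is measured by a very small $\varepsilon$. They do not affect
  the gain $\delta^\eta$ in \eqref{eq:gain}. This is why tangencies of
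  any bounded order can be allowed.
\end{remark}

\section{Proofs}\label{sec:proofs}

We begin with the $L^2$-estimate. It is the usual proof of Marstrand's
theorem, carried out on an interval of parameters so short that the
graphs may be replaced by their tangents. We will use repeatedly that
\begin{equation}\label{eq:trivial}
  \|\psi_\delta * \nu\|_{L^1} \leq C \nu(\R), \qquad
  \|\psi_\delta(\cdot - y) - \psi_\delta(\cdot - y')\|_{L^1}
  \leq C \frac{|y - y'|}{\delta} .
\end{equation}

\begin{lemma}\label{lem:L2}
  Let $\delta^{1/4} \leq \rho \leq 1$, $\ell = \delta/\rho$ and
  $t_0 \in J$. Let $\nu$ be a measure on $\Omega$ of mass at most $1$,
  such that for all $y$ and $\sigma$,
  \[
    \nu \{\, x : |\Pi_{t_0}(x) - y| \leq \delta, \
    |\Pi_{t_0}'(x) - \sigma| \leq \rho \,\} \leq M .
  \]
  Then
  \[
    \frac{1}{\ell} \int_{J \cap [t_0 - \ell, t_0 + \ell]}
    \|\psi_\delta * \Pi_t \nu\|_{L^1} \dd t
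    \leq C \bigl( (M/\delta)^{1/2} + \delta^{1/2} \bigr) .
  \]
\end{lemma}

\begin{proof}
  Put $L_u(x) = \Pi_{t_0}(x) + u \Pi_{t_0}'(x)$. For $|u| \leq \ell$
  we have $|\Pi_{t_0+u} - L_u| \leq C\ell^2 \leq C\delta^{3/2}$. The
  values of $L_u$ lie in a fixed bounded interval, and
  $\psi_\delta * L_u \nu$ has $L^1$-norm at most $C\delta$ outside a
  slightly larger interval. By \eqref{eq:trivial} and the
  Cauchy--Schwarz inequality,
  \begin{equation}\label{eq:linear}
    \|\psi_\delta * \Pi_{t_0+u} \nu\|_{L^1}
    \leq C \|\psi_\delta * L_u \nu\|_{L^2} + C \delta^{1/2} .
  \end{equation}

  Let $w \geq 0$ be a Schwartz function with $w \geq 1$ on $[-1,1]$
  and with $\hat w$ supported in $[-1/2, 1/2]$. Plancherel's theorem
  gives
  \[
    \frac{1}{\ell} \int w(u/\ell) \|\psi_\delta * L_u \nu\|_{L^2}^2 \dd u
    = \iint K \bigl( j_{t_0}^2(x) - j_{t_0}^2(x') \bigr) \dd \nu(x) \dd \nu(x'),
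  \]
  where
  \[
    K(y, \sigma) = \frac{1}{\delta} \int |\hat\psi(\xi)|^2 \,
    \hat w(\xi\sigma/\rho) \, e^{-2\pi i \xi y/\delta} \dd \xi .
  \]
  If $|\sigma| > \rho$, then $K(y,\sigma) = 0$, so transversal pairs
  do not contribute. If $|\sigma| \leq \rho$, two integrations by
  parts show that
  $|K(y,\sigma)| \leq C\delta^{-1}(1 + |y|/\delta)^{-2}$. Dividing the
  $y$-axis into intervals of length $\delta$ and using the assumption,
  we find that the double integral is at most $CM/\delta$. The lemma
  follows from \eqref{eq:linear} and the Cauchy--Schwarz inequality in
  $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
  Since $\mu(\Omega) \leq C\|\mu\|_s$, we may normalise so that
  $\mu(\Omega) \leq 1$ and $\|\mu\|_s \leq 1$. We may also assume that
  $\delta$ is small. Take the sets from Lemma~\ref{lem:trans}, fix
  $r$, and let $\mu_r$ be the restriction of $\mu$ to $\Omega_r$. Put
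  $\rho = r^{1-\eta}$ and $\ell = \delta/\rho$.

  For $t_0 \in J$ we apply Lemma~\ref{lem:L2} to the restriction of
  $\mu$ to $G_{r,t_0}$, with $M = C\delta^{1+\eta}$, and we estimate
  the rest of $\mu_r$ by \eqref{eq:trivial}. This gives
  \[
    \frac{1}{\ell} \int_{J \cap [t_0 - \ell, t_0 + \ell]}
    \|\psi_\delta * \Pi_t \mu_r\|_{L^1} \dd t
    \leq C \delta^{\eta/2} + C \mu(\Omega_r \setminus G_{r,t_0}) .
  \]
  Integrate over $t_0 \in J$. Each $t \in J$ is counted for a set of
  $t_0$ of length at least $\ell$, so \eqref{eq:deleted} implies
  $\int_J \|\psi_\delta * \Pi_t \mu_r\|_{L^1} \dd t \leq C\delta^\varepsilon$.
  There are at most $C\log(1/\delta)$ values of $r$, and the points in
  no $\Omega_r$ are handled by \eqref{eq:deleted} and
  \eqref{eq:trivial}. This proves \eqref{eq:main}, with a smaller
  $\varepsilon$, which we now keep fixed.

  Let $F_\delta(t) = \|\psi_\delta * \Pi_t \mu\|_{L^1}$ and
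  $E_\delta = \{\, t : F_\delta(t) > 2\delta^{\varepsilon/2} \,\}$. By
  \eqref{eq:trivial}, $F_\delta$ has Lipschitz constant at most
  $C/\delta$. Hence $F_\delta > \delta^{\varepsilon/2}$ within
  distance $c\delta^{1+\varepsilon/2}$ of $E_\delta$. By
  \eqref{eq:main} this neighbourhood has length at most
  $C\delta^{\varepsilon/2}$, so $E_\delta$ is covered by $C/\delta$
  intervals of length $\delta^{1+\varepsilon/2}$. The set of $t$ which
  belong to $E_{2^{-j}}$ for infinitely many $j$ therefore has
  dimension at most $d = 1/(1 + \varepsilon/2)$.

  For all other $t$, the measure $\Pi_t \mu$ satisfies
  \eqref{eq:criterion}. Moreover
  $\|\psi_\delta * \Pi_t \mu\|_{L^\infty} \leq C/\delta$, so for all
  small $\delta = 2^{-j}$,
  \[
    \|\psi_\delta * \Pi_t \mu\|_{L^p}^p \leq C \delta^{\varepsilon/2 - (p-1)} .
  \]
  Hence the density is in $L^p$ whenever $1 < p < 1 + \varepsilon/2$.
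\end{proof}

\begin{proof}[Proof of Theorems~\ref{the:length} and \ref{the:curves}]
  Let $\dim E > 1$. By Frostman's lemma there are $s \in (1,2]$ and a
  probability measure $\mu$ on a compact set $\Omega \subset E$ with
  $\|\mu\|_s < \infty$. The matrix with rows
  $v(t), \ldots, v^{(n-1)}(t)$ and its inverse are bounded on $J$, so
  \eqref{eq:curve} is $(n-1,0)$-transversal on $\Omega$. Whenever
  $\Pi_t \mu$ is absolutely continuous, $\Pi_t(\Omega)$ has positive
  length. So Theorem~\ref{the:length} follows from
  Theorem~\ref{the:main}.

  For Theorem~\ref{the:curves}, fix $t_0 \in J$. The map
  $f \mapsto (f(t_0), \ldots, f^{(k)}(t_0))$ is bi-Lipschitz on
  $\mathcal{F}$, and it identifies $\mathcal{F}$ with a bounded Borel
  set in $\R^{k+1}$ of dimension larger than $1$. On this set,
  $\Pi_t(f) = f(t)$ is $(k,0)$-transversal. As above, there is a
  compact subset $\Omega$ such that $\Pi_t(\Omega)$ has positive
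  length for almost every $t$. The union of the corresponding graphs
  is compact, and has positive area by Fubini's theorem.
\end{proof}

Some preparations are needed for the Belykh map. By a \emph{segment}
we mean a vertical segment $W$ in the square with length $|W| > 0$,
and $m_W$ denotes normalised length on $W$. The \emph{itinerary} of a
point $z$ is the sequence $a_0, a_1, \ldots$ of values of $a$ at
$z, T_\lambda z, \ldots$ The points of $W$ with given
$a_0, \ldots, a_{n-1}$ form an interval. If it has positive length we
call it a \emph{piece of order $n$}. It is mapped by $T_\lambda^n$
affinely onto a segment which is $\beta^n$ times as long.

We say that a probability measure is \emph{$K$-regular} if it can be
written as $\int m_W \dd \omega(W)$, where $\omega$ is a probability
measure on segments with $\int |W|^{-1} \dd \omega \leq K$. For such a
measure,
\begin{equation}\label{eq:regular}
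  \begin{split}
    &\text{the strip } \{|y - \kappa x| \leq u\} \text{ has measure at most } 2Ku, \\
    &\text{each choice of } a_0, \ldots, a_{i-1}
    \text{ has measure at most } 2K\beta^{-i},
  \end{split}
\end{equation}
since these sets meet each segment in length at most $2u$ and
$2\beta^{-i}$ respectively. The following is a growth lemma of a
standard kind.

\begin{lemma}\label{lem:growth}
  For each $\lambda$ there is a number $K(\lambda)$ such that
  $T_\lambda^n m_W$ is $(K(\lambda)/|W|)$-regular for all $W$ and
  $n \geq 0$. Every \textsc{srb}-measure of $T_\lambda$ is
  $K(\lambda)$-regular and invariant.
\end{lemma}

\begin{proof}
  Take $q$ with $\beta^q > q + 1$. The symbols $a_0, \ldots, a_{q-1}$
  can change only across finitely many lines, and those which concern
  $a_i$ all have slope $\kappa(\lambda/\beta)^i$. So there is a
  $u_0 > 0$ such that a segment of length at most $u_0$ meets at most
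  one line for each $i$, and has at most $q + 1$ pieces of order $q$.

  Let $N_n$ be the number of pieces of order $n$ of $W$. Their images
  under $T_\lambda^n$ have total length at most $2\beta^n$. Cutting
  the images into segments of length at most $u_0$, we get
  \[
    N_{n+q} \leq (q+1) ( 2\beta^n/u_0 + N_n ) .
  \]
  Together with $N_n \leq 2^n$, this implies
  $N_n \leq K(\lambda)\beta^n$ for some $K(\lambda)$ independent of
  $W$. If $W_i$ are the pieces, then $T_\lambda^n m_W$ is the average
  of the measures $m_{T_\lambda^n W_i}$ with weights $|W_i|/|W|$, and
  \[
    \sum_i \frac{|W_i|}{|W|} \, \frac{1}{\beta^n |W_i|}
    = \frac{N_n}{\beta^n |W|} \leq \frac{K(\lambda)}{|W|} .
  \]

  It follows that all $T_\lambda^n m$ are $K(\lambda)$-regular, and so
  are their averages. Regularity passes to weak limits. Indeed, the
  closed segments together with the single points form a compact
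  space, on which $m_W$ is continuous and $|W|^{-1}$ is lower
  semicontinuous. By \eqref{eq:regular}, an \textsc{srb}-measure gives
  no mass to the line of discontinuity, and hence it is invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:belykh}]
  Fix $\lambda_* \in (1/\beta, 1)$ and choose $s \in (1,2]$ with
  $1/\beta \leq \lambda_*^s$. By Proposition~\ref{pro:series},
  Theorem~\ref{the:main} applies to the family \eqref{eq:series} on an
  interval $J \subset (0,1)$ around $\lambda_*$. Let $\varepsilon$ be
  the exponent in \eqref{eq:main}. Fix an integer $K$ and put
  $\Lambda = \{\, \lambda \in J : K(\lambda) \leq K \,\}$. Countably
  many such sets cover $(1/\beta, 1)$, so it is enough to prove the
  statement for all $\lambda \in \Lambda$ outside a null set. Below,
  constants may depend on $K$.

  For $\delta = 2^{-j}$, let $u = \delta^{\varepsilon/10}$ and let $n$
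  be the least integer with $(\max J)^n \leq \delta^2$. Choose a
  $u$-dense subset of $\Lambda$ with at most $C/u$ elements. Consider
  all pairs $(\lambda_0, V)$, where $\lambda_0$ is in this subset and
  $V$ is a segment with both endpoints in $u\Z^2$. There are at most
  $Cu^{-4}$ pairs. For each of them, let $\nu_{\lambda_0, V}$ be the
  distribution of the sequence
  \begin{equation}\label{eq:sequence}
    (a_{n-1}, a_{n-2}, \ldots, a_0, b_1, b_2, \ldots),
  \end{equation}
  where $(a_i)$ is the $T_{\lambda_0}$-itinerary of an $m_V$-random
  point, and the $b_i$ are independent fair signs.

  For $i \leq n$, the measure $T_{\lambda_0}^{n-i} m_V$ is
  $(K/u)$-regular. By \eqref{eq:regular}, a cylinder of length $i$ has
  $\nu_{\lambda_0,V}$-measure at most $2Ku^{-1}\beta^{-i}$. The same
  holds for $i > n$, since $\beta \leq 2$. Thus
  $\|\nu_{\lambda_0,V}\|_s \leq C/u$. By \eqref{eq:main}, the function
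  \[
    R_\delta(\lambda) = \sum_{(\lambda_0, V)}
    \|\psi_\delta * \Pi_\lambda \nu_{\lambda_0, V}\|_{L^1}
  \]
  satisfies
  $\int_J R_\delta \dd\lambda \leq C u^{-5} \delta^\varepsilon = C\delta^{\varepsilon/2}$.
  Hence $\sum_j R_{2^{-j}}(\lambda) < \infty$ for almost every
  $\lambda \in J$.

  Let $\lambda \in \Lambda$ be such a parameter, let
  $\mu = \int m_W \dd\omega(W)$ be an \textsc{srb}-measure of
  $T_\lambda$, and let $\bar\mu$ be its projection to the first
  coordinate. We claim that
  \begin{equation}\label{eq:coupling}
    \|\psi_\delta * \bar\mu\|_{L^1} \leq R_\delta(\lambda) + C n u + C\delta .
  \end{equation}

  Take $\lambda_0$ in the chosen subset with
  $|\lambda - \lambda_0| \leq u$. Pick $W$ according to $\omega$, and
  then $z = (x,y)$ according to $m_W$. Let $x_0$ be a point of
  $u\Z \cap [-1,1]$ within $u$ of $x$, and let $I$ be the largest
  interval with endpoints in $u\Z$ inside the vertical range of $W$.
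  Except with probability $2u \int |W|^{-1} \dd\omega \leq 2Ku$, the
  interval $I$ has positive length and contains $y$. Given this event
  and $W$, the point $z_0 = (x_0, y)$ has distribution $m_V$, where
  $V = \{x_0\} \times I$.

  We compare the orbit of $z$ under $T_\lambda$ with that of $z_0$
  under $T_{\lambda_0}$. As long as the itineraries agree, the second
  coordinates are equal, and the distances $d_i$ between the first
  coordinates satisfy $d_{i+1} \leq \lambda d_i + 2u$. So
  $d_i \leq Cu$. If the itineraries first differ at time $i$, then
  $T_\lambda^i z$ lies in the strip $\{|y - \kappa x| \leq Cu\}$. By
  invariance and \eqref{eq:regular}, the probability that this happens
  for some $i < n$ is at most $Cnu$.

  Otherwise, the first coordinate of $T_\lambda^n z$ is
  \[
    (1-\lambda) \sum_{i=0}^{n-1} a_{n-1-i} \lambda^i + \lambda^n x,
  \]
  which is within $2\delta^2$ of the image of \eqref{eq:sequence}
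  under $\Pi_\lambda$. This coordinate has distribution $\bar\mu$,
  again by invariance. The image of \eqref{eq:sequence} is distributed
  according to a combination of the measures
  $\Pi_\lambda \nu_{\lambda_0,V}$, with non-negative weights of sum at
  most $1$. Now \eqref{eq:coupling} follows from \eqref{eq:trivial}.

  Since $n \leq C\log(1/\delta)$, the right-hand side of
  \eqref{eq:coupling} is summable over $\delta = 2^{-j}$. So $\bar\mu$
  is absolutely continuous by \eqref{eq:criterion}. If $Z$ is a Borel
  set of zero area, then $\bar\mu$-almost every vertical line meets
  $Z$ in zero length, and therefore
  $\mu(Z) = \int m_W(Z) \dd\omega(W) = 0$.
\end{proof}

\end{document}
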